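\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\bL}{\mathbb L}
\newcommand{\bT}{\mathbb T}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fa}{\mathfrak a}
\newcommand{\rU}{\mathrm U}
\newcommand{\sH}{\mathsf H}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\tr}{\operatorname{tr}}

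\begin{document}
\title{Kato's main conjecture for modular forms at odd non-Eisenstein primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Kato's main conjecture, on every Teichm\"uller branch, for every newform of weight at least two and every odd prime at which the residual representation is irreducible. There is no condition on the level, the nebentypus, the reduction type or the size of the Galois image. The proof uses Eisenstein congruences on $\rU(3,1)$ over patched tame cyclotomic variables. The usual appeal to an anticyclotomic $\mu$-invariant is replaced by an iteration of these congruences, combined with Mumford's embedding theorem for theta constants.
\end{abstract}
\maketitle

\section{Introduction}

Kato's main conjecture \cite[Conj.~12.10]{Kato} compares the zeta element of a newform with the second Iwasawa cohomology group of its Galois representation. Castella, Liu and Wan \cite{CLW26} recently proved its self-dual branch for nonordinary forms of squarefree level and small weight. Here we prove all of its branches, for all newforms, at every odd prime where the residual representation is irreducible.

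\subsection{Main results}
Let $f\in S_k(\Gamma_1(N))$ be a newform of weight $k\ge2$ and let $p$ be an odd prime. Let $\cO$ be the ring of integers of a large finite extension of $\Q_p$, with uniformiser $\varpi$. Let $T_f$ be a stable $\cO$-lattice in the representation attached to $f$, normalised as in \cite{Kato}. A bar denotes reduction modulo $\varpi$. Put
\[
\widetilde\Gamma=\mathrm{Gal}(\Q(\mu_{p^\infty})/\Q)=\Delta\times\Gamma,\qquad \Lambda=\cO[\![\Gamma]\!],\qquad
\mathbf H^i=\varprojlim_n H^i(\Z[\mu_{p^n},1/p],j_*T_f).
\]
Choose bases $\gamma^\pm$ of the eigenspaces of complex conjugation on $T_f$. When $\bar T_f$ is irreducible, Kato attaches to $\gamma^++\gamma^-$ a class $\mathbf z_f\in\mathbf H^1$.

\begin{conj}[Kato]\label{conj}
For every character $\eta$ of $\Delta$,
\[
\mathrm{char}_\Lambda\bigl(\mathbf H^{1,\eta}/\Lambda\mathbf z_f^\eta\bigr)=\mathrm{char}_\Lambda\bigl(\mathbf H^{2,\eta}\bigr).
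\]
\end{conj}

\begin{thmintro}\label{thmA}
If $p$ is odd and $\bar T_f$ is irreducible, then Conjecture~\ref{conj} holds.
\end{thmintro}

The main theorem of \cite{CLW26} concerns the single branch $\eta=\omega^{k/2}$, where $\omega$ is the Teichm\"uller character. It assumes trivial nebentypus, squarefree $N$, good nonordinary reduction, $k<p$, distinct roots of the Hecke polynomial at $p$, and a root number condition when $k>2$. These hypotheses imply that $\bar T_f$ is irreducible, so Theorem~\ref{thmA} contains that result.

\subsection{Strategy of the proof}
We patch tame Dirichlet characters of $p$-power order into a character $\Psi$ with values in a power series ring $A$. The failure of Conjecture~\ref{conj} is then measured by an element $\fd\in A$. Over an imaginary quadratic field $K$, Beilinson--Flach elements show that $\fd D$ divides $\cL$. Here $D$ is the determinant of a Greenberg Selmer complex and $\cL$ is the corresponding $L$-function. It remains to show that $\cL$ divides $D$, up to auxiliary Euler factors.

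For this we use a Klingen Eisenstein series on $\rU(3,1)$ whose constant terms are multiples of $\cK\cL$, where $\cK$ is a Dirichlet $L$-function. Two difficulties arise away from the self-dual branch.

The first is that $\cK$ and $\cL$ may have common zeros. We prove a determinantal form of Ribet's lemma that accounts for both factors at once, without any residual hypothesis (Proposition~\ref{ribet}).

The second is that no known theorem on $\mu$-invariants gives $\bar\cL\ne0$. Suppose that $\bar\cL$ vanishes for a form $\phi$ on the definite group $\rU(2)$. The Selmer groups are generically trivial over $\bar A$, so the Eisenstein series must vanish modulo $\varpi$. Its Fourier--Jacobi expansion then gives the same vanishing for the product of $\phi$ with any theta constant. We repeat this argument. Since theta constants separate points modulo $p$, we eventually reach every form on $\rU(2)$, including a CM form whose $L$-function is nonzero modulo $\varpi$.

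\subsection{Applications}
\begin{corintro}\label{corB}
Suppose that $p\nmid 2N$, that $f$ is nonordinary at $p$, and that $k\le p+1$. Then Conjecture~\ref{conj} holds for $f$ and all its Dirichlet twists. If $k<p$ and $f$ has trivial nebentypus, the signed main conjectures of Lei--Loeffler--Zerbes \cite{LLZ} hold for each sign and branch whose signed $p$-adic $L$-function is nonzero.
\end{corintro}

In particular this covers every elliptic curve over $\Q$ at every odd prime of good supersingular reduction.

\subsection{Relation to prior work}
Kato \cite{Kato} proved one divisibility under a large image hypothesis. For ordinary forms the opposite one was studied in \cite{SU,BCS,Xu1,Xu2}, and for supersingular elliptic curves in \cite{BSTW}. Fouquet--Wan \cite{FW} allow any reduction type for forms on $\Gamma_0(N)$. They impose a genericity condition at $p$ and require a suitable ramified Steinberg prime. They also treat universal families, which we do not.

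Several of our tools come from earlier work.
\begin{itemize}
\item The patching of tame characters, and the use of commutators to prescribe Bockstein maps, appear in \cite{OAI}. Fan--Wan and Xu developed them to remove large image hypotheses; see \cite[\S\S1.5, 1.7]{Xu2}. Section~\ref{sec:prelim} is a version of this method, in the ultrafilter formalism of \cite{Sw}.
\item Eisenstein congruences on $\rU(3,1)$, and the testing of Fourier--Jacobi coefficients against CM forms, are due to Wan \cite{Wan} and Castella--Liu--Wan \cite{CLW22}.
\item Section~\ref{sec:BF} follows the comparison of Beilinson--Flach and Kato classes in \cite{BDV,BSTW,CLW26}.
\item The determinant in Proposition~\ref{ribet} is in the spirit of \cite{DKSW}.
\item The passage to bad primes through zeta elements in families follows \cite{Na,FW}.
\end{itemize}
The main new steps are Proposition~\ref{ribet} and the iteration in Theorem~\ref{divis}.

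\subsection{Remarks on the hypotheses}
We do not treat $p=2$ or reducible $\bar T_f$, and these are the only cases of Kato's conjecture left out. Irreducibility is used for the integrality of zeta elements and for level raising. Sections~\ref{sec:BF}--\ref{sec:nonv} deal with good primes at which the Hecke polynomial has distinct roots. The other primes are reduced to these in \S\ref{sec:bad}.

\section{Preliminaries}\label{sec:prelim}

We write $c$ for complex conjugation and $\varepsilon$ for the cyclotomic character, which has Hodge--Tate weight $1$. The symbol $\doteq$ means equality up to a unit. We enlarge $\cO$ when needed. Throughout, $S$ is a finite set of primes different from $p$ that contains the other prime factors of $N$.

\subsection{Tame towers}\label{sec:towers}
Fix a nonprincipal ultrafilter on the positive integers. All limits in $n$ refer to it. A \emph{tower} $Q$ is a list of $r\ge2$ sequences $\ell_i=(\ell_{i,n})_n$ of primes outside $S$, distinct for each $n$, with surjections $(\Z/\ell_{i,n})^\times\to\Z/p^n$. It defines characters
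\[
\Psi_n:G_\Q\to A_n^\times,\qquad A_n=\cO[(\Z/p^n)^r],\qquad A=\varprojlim A_n=\cO[\![x_1,\dots,x_r]\!],
\]
where $1+x_i$ generates the image of inertia at $\ell_i$. Put $\Sigma=S\cup Q$. We usually omit $n$.

A sequence of elements of $A_n$ has a limit in $A$. So does a sequence of complexes of free $A_n$-modules of bounded rank. This applies to Selmer complexes unramified outside $\Sigma\cup\{p\}$, because $\#\Sigma$ is constant. Their limit cohomology is computed by limits of cochains, regarded as cochains on the ultraproduct of the Galois groups. Duality passes to the limit \cite{Sw}.

Call $g\in G_{\Q^{\rm ab}}$ \emph{general} if it has no eigenvalue $1$ in the representation of any newform of weight at least two. For one newform this condition is open and dense, by Ribet's open image theorem or, in the CM case, by class field theory. General elements are therefore dense, by Baire's theorem. We require of every tower:
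\begin{itemize}
\item[(T1)] For each $i$, either the Frobenius at $\ell_i$ converges to a general element, or the character formed from $\ell_1,\dots,\ell_{i-1}$ has nontrivial limit at $\ell_i$.
\item[(T2)] The elements $\Psi(w)$, for $w\in S\cup\{p\}$, are multiplicatively independent over $\Z_p$.
\end{itemize}
By (T1), the Euler factor at $\ell_i$ of any newform has nonzero limit in $\cO[\![x_1,\dots,x_{i-1}]\!]$.

Let $L_0/\Q$ be finite Galois, and let $\tau\in G_{\Q^{\rm ab}}$ have pro-order prime to $p$. A tower has \emph{type $\tau$} if all its Frobenius elements are conjugate to $\tau$ on $L_0$. Such towers exist. Indeed, the Kummer map $G_{\Q^{\rm ab}}\to\Z_p^{S\cup\{p\}}$ is surjective. So we can choose general elements near $\tau$ whose images span $\Q_p^{S\cup\{p\}}$, and apply the Chebotarev theorem.

\subsection{Bockstein maps}
Let $y:A\to F$ be a continuous homomorphism to a local field, such that $1+y(x_i)$ has infinite order for some $i$. Let $W_0$ be a representation of $G_\Q$ over $F$, unramified outside $S\cup\{p\}$. Assume that it is absolutely irreducible or a sum of two nonisomorphic absolutely irreducible representations. Put $W=W_0\otimes\Psi_y^e$, with $e\in\{\pm1,\pm2\}$.

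Consider a Selmer complex for $W$ with no condition at $Q$. Assume that its cohomology consists of a Selmer group $H\subset H^1(W)$ in degree one and of $H'^*$ in degree two, where $H'\subset H^1(W^*(1))$ is the dual Selmer group. If $W$ is reducible, assume that $H$ and $H'$ inject into $H^1(W_1)$ and $H^1(W_1^*(1))$ for one summand $W_1$. Otherwise put $W_1=W$.

\begin{lem}\label{bock}
We can append primes to the tower, preserving its type, with the following effect. Over the ring $F[\![x']\!]$ of new variables, the Selmer complex is
$H[\![x']\!]\to H'^*[\![x']\!]$, and the entries of this matrix have linearly independent linear terms.
\end{lem}

\begin{proof}
Let $\sigma$ generate tame inertia at $\ell_i$, and put $g_1=\tau\cdot\sigma\cdot c\sigma c$. This element fixes $\mu_{p^n}$ and the $p^n$-th roots of the primes in $\Sigma\cup\{p\}$, since $c$ acts by $-1$ on the Kummer group. It equals $\tau$ on $L_0$ and has no eigenvalue $1$ on $W$. Let $\mathcal H$ be the subgroup acting trivially on $W$, $L_0$ and $\mu_{p^n}$. We use primes $\ell$ with Frobenius $\varphi=g_1[g,g']$, where $g,g'\in\mathcal H$. They satisfy (T1). The local cohomology of $W$ at $\ell$ vanishes, so the complex at $x'=0$ is unchanged. The additive character $\chi_\ell$ of conductor $\ell$ is trivial on the decomposition groups at $\Sigma\cup\{p\}$.

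The coefficient of the variable attached to $\ell$ is the pairing $B_\ell(a,b)=\langle\chi_\ell\cup a,b\rangle$ on $H\times H'$. The class $a\cup b$ has trivial local invariants, so $a\cup b=d\epsilon$ for a cochain $\epsilon$ unramified outside $\Sigma\cup\{p\}$. Fix these cochains for bases of $H$ and $H'$ before choosing $\ell$. Locally at $\ell$ we have $a=d\alpha$, with $\alpha=(\varphi-1)^{-1}a(\varphi)$. Only $\ell$ contributes to the duality pairing. Hence, up to a unit depending on $\ell$,
\[
B_\ell(a,b)=\mathrm{inv}_\ell\bigl(\chi_\ell\cup(\epsilon-\alpha\cup b)\bigr)=(\epsilon-\alpha\cup b)(\varphi).
\]
Passing from $g_1$ to $g_1[g,g']$ changes this by
\begin{equation}\label{comm}
\pm\bigl(\langle a(g),b(g')\rangle-\langle a(g'),b(g)\rangle\bigr).
\end{equation}

The element $\sigma$ is central modulo $\mathcal H$, and it acts on $W$ and $W^*(1)$ by distinct scalars different from $1$. So restriction to $\mathcal H$ is injective on $H^1$, and the summands of $W\oplus W^*(1)$ are pairwise nonisomorphic. By semisimplicity, the span of the values of our cocycles on $\mathcal H$ contains
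$\mathrm{Hom}(H,W_1)\oplus\mathrm{Hom}(H',W_1^*(1))$.
The forms \eqref{comm} therefore span all bilinear forms on $H\times H'$. Append finitely many primes whose $B_\ell$ span this space.
\end{proof}

\subsection{Kato's Euler system}
Consider a complex $[R^{e+1}\to R^e]$ in degrees $1,2$ over a domain $R$, with torsion $H^2$. Its signed maximal minors form a nonzero class $z^\circ\in H^1$, well defined up to a unit. On each branch, the complex computing $\mathbf H^i$ has this form \cite[Thm.~12.4]{Kato}. Write $\mathbf z_f=\fd_f\,z^\circ$. Conjecture~\ref{conj} says that $\fd_f$ is a unit.

Call a character $s$ of $\widetilde\Gamma$ \emph{general} if its weight is not an integer and no $s\varepsilon^j$ with $j\in\Z$ meets the support of $\mathbf H^2$ or $\mathbf H^1/\mathbf z$ for any newform. This excludes countably many characters. By Weierstrass preparation, it suffices to prove that $\fd_f(s)$ is a unit for all general $s$. Fix such an $s$ and put $T=T_f(s)$.

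The zeta elements of the twists of $f$ by the characters $\psi$ of $A_n$, with Euler factors at $Q$ removed, are the components of one Iwasawa class for $T_f\otimes\Psi_n$. This class is integral. Indeed, by \cite[\S\S13.6--13.12]{Kato} it becomes integral after multiplication by a product of smoothing factors and Euler factors, which is a nonzerodivisor modulo $\varpi$. The Iwasawa cohomology is $\Lambda$-free because $\bar T_f$ is irreducible, so that product cannot clear a power of $\varpi$.

Specialising at $s$ and taking the limit gives a class $z$ in the first cohomology of
\[
C(T)=\lim_n\RG(\Z[1/pQ],j_*T\otimes\Psi_n)=[A^{e+1}\to A^e].
\]

\begin{prop}\label{defect}
We have $z=\fd(T)z^\circ$ with $\fd(T)\in A$, and the constant term of $\fd(T)$ is a unit multiple of $\fd_f(s)$. The same relation holds after removing the Euler factors at $S$ from $z$ and the local conditions at $S$ from $C(T)$.
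\end{prop}

\begin{proof}
Setting the last variable to zero multiplies the classes $z$ and $z^\circ$ of the shorter tower by the same Euler factor. This follows from the norm relation and the localisation sequence. The factor is nonzero by (T1). By induction $z^\circ\ne0$, so $\fd(T)$ is defined in $\mathrm{Frac}(A)$, and it is compatible with removing variables. The same reasoning applies to the primes of $S$.

It remains to show that $\fd(T)$ is regular at each height one prime $P$. Choose a point $y$ of $V(P)$ at which some $1+x_i$ has infinite order. We can also require that the local $H^0$ and $H^2$ vanish at $Q\cup\{p\}$, and at $S$ too if $P=(\varpi)$. If $P\neq(\varpi)$ we take $y$ of characteristic zero. These choices are possible by (T1), (T2) and the generality of $s$.

Lemma~\ref{bock} applies, with $\dim H=\dim H'+1$. The maximal minors of a generic matrix of this shape have no common factor. So in the enlarged tower the coordinates of $z^\circ$ are coprime in the local ring at $(y,0)$. As $z$ is integral, $\fd(T)$ is regular there. Setting $x'=0$ shows that the original $\fd(T)$ is regular at $y$, hence at $P$.
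\end{proof}

\subsection{Selmer determinants}
Let $K$ be an imaginary quadratic field, unramified outside $S$, in which $p=v\bar v$ splits. Write $-d_K$ for its discriminant and $\epsilon_K$ for its character. Let $U$ be an $\cO$-representation of $G_K$ and $\delta$ an odd character of $G_\Q$, both unramified outside $S\cup\{p\}$. The relative complexes
\[
\RG(G_{K,\Sigma\cup p},G_v;U\Psi),\qquad \RG(G_{\Q,\Sigma\cup p},G_p;\delta\Psi^2)
\]
are represented by square matrices in degrees $1,2$, by duality and the Euler characteristic formula. Let $D(U)$ and $D(\delta)$ be their determinants.

\begin{cor}\label{generic}
Given finitely many $U$ and $\delta$, we can enlarge the tower, preserving its type, so that all the $D(U)$ and $D(\delta)$ are nonzero in $\bar A$.
\end{cor}

\begin{proof}
We may treat the residual constituents one at a time, at points $y$ of characteristic $p$ where all $x_i$ and all $\Psi(w)-1$ are nonzero. Appending primes preserves any nonvanishing already obtained, because the new Euler factors are nonzero in $\bar A$.

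First take an irreducible $W$ over $\Q$ with the strict condition at $p$. Then $\dim H\le\dim H'$, so Lemma~\ref{bock} makes the strict Selmer group vanish generically. This settles $\delta$.

Now let $\bar U$ be irreducible and put $W_0=\mathrm{Ind}_K^\Q\bar U$. Here $\dim H=\dim H'$. If $W_0$ is irreducible, Lemma~\ref{bock} gives the result. Otherwise $W=W_1\oplus W_2$ with $W_2=W_1\otimes\epsilon_K$. The kernels of the projections of $H$ and $H'$ to the first summand lie in the strict Selmer groups of $W_2$ and $W_2^*(1)$. Once these have been made to vanish, Lemma~\ref{bock} applies again.
\end{proof}

\section{Beilinson--Flach elements}\label{sec:BF}

From now on $d_K$ is odd and prime to $N$. We extend scalars so that $\cO\supset W(\overline{\mathbf F}_p)$. Limits then have coefficients in the completed ultrapower of $\cO$, a complete discrete valuation ring with uniformiser $\varpi$. These extensions do not affect divisibility, and we keep the notation $A$.

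\subsection{$p$-adic $L$-functions}
Let $U$ be an algebraic Hecke character of $K$, or the twist of a newform by one. Suppose that it is crystalline, with weights $-a_i$ at $v$ and $b_i$ at $\bar v$, where $b_i\ge2$ and $a_i>b_i+3$. Let $\Omega,\Omega_p$ be the CM periods. Define $\cL(U)$ by its values at the characters $\psi$ of $A_n$:
\begin{equation}\label{Ldef}
\psi(\cL(U))=\prod_i a_i!\,(2\pi i)^{b_i-1}(\Omega_p/\Omega)^{a_i+b_i}\cdot L^\Sigma\bigl((U\psi)^*(1),0\bigr).
\end{equation}
In this range the usual interpolation factors at $p$ are congruent to $1$. So if $U$ has rank one, Katz's measure \cite[II.4.14]{dS} shows that $\cL(U)\in A_n$, and that its reduction depends only on $\bar U$, up to a unit. The same is true if we restore the Euler factors at primes of $S$ where $U$ is unramified.

Let $\Gamma_K$ be the Galois group of the $\Z_p^2$-extension of $K$. Let $\mathbf h$ be the canonical CM Hida family of tame level $d_K$ \cite[\S3.1]{CLW26}. Write $X$ for its weight variable, with $X=0$ in weight one. By \cite[Thm.~4.20]{BSTW}, its cuspidal congruence ideal is generated by an element $H_{\mathbf h}$, the class number of $K$ times the anticyclotomic Katz function. Multiplication by $H_{\mathbf h}$ converts the Petersson norm normalisation of Rankin--Selberg values into \eqref{Ldef}; see \cite[\S4.1]{CLW26}.

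\begin{lem}\label{hida}
Let $g$ be a newform whose level is supported on $S$ and prime to $d_K$, and let $j\in\Z$. There is an element of $A_n[\![\Gamma_K]\!]$ whose value at each $\xi$ in the above range is a unit multiple of $\cL(T_g(j)\xi)$. The reduction of this value depends only on $\bar T_g(j)$, up to a unit.
\end{lem}

\begin{proof}
By Hida's construction \cite{Hi}, the element is $H_{\mathbf h}$ times the $\mathbf h$-coefficient of a family of ordinary cusp forms
\[
e_{\rm ord}\,\mathrm{Tr}\bigl((q\,d/dq)^t g_\Psi\cdot E_\Psi\bigr).
\]
Here $g_\Psi$ is the conjugate of $g$, twisted by the tautological character and depleted at $\Sigma\cup\{p\}$. The Eisenstein series $E_\Psi$ has coefficients in $A_n$, and $\mathrm{Tr}$ is the trace to tame level $d_K$. The functional we apply is integral by the definition of the congruence ideal. For a fixed member of $\mathbf h$, the reductions of both $q$-expansions depend only on $\bar T_g(j)$.
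\end{proof}

When $p\nmid N$, write $\cL_{\rm Gr}$ for this function attached to $f$. Write $\cL_{\rm Gr}(T)$ for its value at the point $T=T_f(s)$ of the cyclotomic line.

\subsection{Explicit reciprocity laws}
\begin{prop}\label{BF}
Suppose that $p\nmid N$ and that the Hecke polynomial of $f$ at $p$ has distinct roots. Then $\fd(T)\,\fd(T\otimes\epsilon_K)\,D(T)$ divides $\cL_{\rm Gr}(T)$ in $A$.
\end{prop}

\begin{proof}
Fix a character $\psi$ of $A_n$, and put $V=T_f(k-1)\psi[1/p]$. Let $\omega_V\in\mathrm{Fil}^0D_{\rm cris}(V)$ be the differential of the corresponding newform. Choose a root $\alpha$ of slope less than $k-1$, and let $D^+$ be the associated Frobenius eigenline, which is complementary to $\omega_V$. Let $[\ ,\ ]$ be the alternating form for which $[\omega_V,\cdot]$ is the Poincar\'e pairing with the differential of the conjugate newform.

Let $\mathbf z,\mathbf z'$ be Kato's classes for $V$ and $V\otimes\epsilon_K$. Perrin-Riou's regulator $\Log$ sends them to $L_\alpha\omega_V$ and $L'_\alpha\omega_V$ modulo $D^+$, where $L_\alpha,L'_\alpha$ are the usual $p$-adic $L$-functions \cite[Thm.~16.6]{Kato}. These are nonzero on every branch. For a generator $\gamma$ of $\Gamma$, put
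$\log_k=\prod_{j=0}^{k-2}(\log\gamma/\log\varepsilon(\gamma)-j)$.
All Euler factors at $\Sigma$ are removed.

Let $\mathcal{BF}$ be the Beilinson--Flach class of the $\alpha$-stabilised form and $\mathbf h$ \cite{LZ,BL}. Trivialise the ordinary line of $\mathbf h$ by Ohta's differential $\omega_{\mathbf h}$. By Shapiro's lemma, $\mathcal{BF}$ is then a two-variable class for $V$ over $K$, meromorphic in $X$. The reciprocity laws \cite[Thms.~7.1.2, 7.1.5]{LZ}, which allow any nebentypus, give:
\begin{itemize}
\item[(a)] $\Log_{\bar v}\mathcal{BF}$ takes values in $D^+$;
\item[(b)] on $X=0$, we have $\Log_v\mathcal{BF}\equiv u\,[\gamma^+,\gamma^-]^{-1}L_\alpha L'_\alpha\,\omega_V$ modulo $D^+$;
\item[(c)] $R(X)\,[\omega_V,\Log_{\bar v}\mathcal{BF}]=\log_k\cdot\,\psi(\cL_{\rm Gr})$, with $R$ integral and independent of $\psi$.
\end{itemize}
Here $u$ is the value at $\psi$ of a unit of $A_n[\![\widetilde\Gamma]\!]$. See \cite[\S3.5]{CLW26} for the passage from \cite{LZ} to this setting. We explain the normalisations in (b) and (c).

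In (b), the Rankin--Selberg function has the Petersson norm as its period. Its factorisation follows by interpolation along a Coleman family, as in the proof of \cite[Prop.~4.7]{CLW26}. The Petersson norm is $[\omega_V,c\,\omega_V]=\pm2\Omega^+\Omega^-[\gamma^+,\gamma^-]$, up to powers of $2$, $i$ and $2\pi i$. The last of these are absorbed in the Tate twist. After that twist $\det V$ is an Artin motive, so its complex and $p$-adic comparisons give the same algebraic number $[\gamma^+,\gamma^-]$.

In (c), $R$ is the ratio of two functionals on the ordinary line of $\mathbf h$. The first is $H_{\mathbf h}\eta_{\mathbf h}\circ c$, where $\eta_{\mathbf h}$ is Ohta's functional on the quotient. It is integral because $H_{\mathbf h}$ generates the congruence ideal. The second is $\omega_{\mathbf h}$, which generates the integral functionals.

The classes $\mathbf z,\mathbf z'$ form a basis of the cyclotomic cohomology over $K$ after passing to the total ring of fractions. By (a) and (b), a leading polar coefficient of $\mathcal{BF}$ along $X=0$ would vanish. So there is no pole, and on that line
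\[
\mathcal{BF}=\tfrac u2\,[\gamma^+,\gamma^-]^{-1}\bigl(L'_\alpha\mathbf z+L_\alpha\mathbf z'\bigr).
\]
The class $\mathbf z'$ changes sign under $c$. Substituting in (c) therefore gives
\[
\psi(\cL_{\rm Gr})|_{X=0}=\pm\tfrac u2R(0)\,\frac{[\Log\mathbf z,\Log\mathbf z']}{\log_k\cdot[\gamma^+,\gamma^-]}.
\]

By \cite[\S4]{LVZ}, the last fraction is the value at $\mathbf z\wedge\mathbf z'$ of an integral trivialisation of the determinant of local Iwasawa cohomology. This holds over the product of the cyclotomic and unramified towers. It thus applies equivariantly to $\Psi_n$, which is unramified at $p$.

Specialise at $s$ and take the limit. The complex defining $D(T)$ is the fibre of the restriction map from the $\Sigma$-imprimitive complexes of $T$ and $T\otimes\epsilon_K$ to $\RG(\Q_p,T\Psi)$. Hence an integral trivialisation sends $z^\circ\wedge z'^\circ$ to a unit multiple of $D(T)$. Proposition~\ref{defect} now gives
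$\cL_{\rm Gr}(T)\doteq R(0)\,\fd(T)\,\fd(T\otimes\epsilon_K)\,D(T)$.
\end{proof}

\section{Eisenstein congruences}\label{sec:eis}

In this section we work at a fixed level $n$ of the tower.

\subsection{The definite unitary group}
Let $q$ be an odd prime inert in $K$. Let $\mathsf W$ be the positive hermitian plane whose associated quaternion algebra is ramified at $q$ and $\infty$, and put $\sH=\rU(\mathsf W)$. Assume that $S$ contains $2$, $q$ and the factors of $d_K$, and that its primes not dividing $qd_K$ split in $K$. Enlarge $S$ by split primes so that $\sH(\Q_S)$ meets every double coset of the class set.

Let $\sigma$ be the Schur functor of highest weight $(m_1,m_2)$, with $m_1\ge m_2\ge1$. Let $\cA$ be the module of locally constant functions $\phi:\sH(\Q_S)\to\sigma(\cO^2)$ with $\phi(\gamma h)=\sigma(\gamma)\phi(h)$ for $\gamma\in\sH(\Z[1/S])$. An eigenform $\phi$ has a Galois representation $R_\phi$ with $R_\phi^c\cong R_\phi^*(3)$ and weights $m_1+2,m_2+1$ at $\bar v$.

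A Hecke character $\chi$ has \emph{weight $\kappa$} if its conductor is supported on $S$ and its weights at $(v,\bar v)$ are $(-\kappa,0)$. Put
\[
U(\phi,\chi)=R_\phi\otimes\chi,\qquad \delta_\chi=\varepsilon^3\cdot(\chi\circ\mathrm{Ver}),
\]
where $\mathrm{Ver}$ is the transfer. The character $\delta_\chi$ is odd and has weight $3-\kappa$. Fix a character $\lambda$ of weight one with $\lambda\circ\mathrm{Ver}=\varepsilon^{-1}\epsilon_K$.

\subsection{Siegel Eisenstein series}
Let $\kappa>6$ and $d\in\{2,3\}$. Let $E_d(\chi)$ be the holomorphic Siegel Eisenstein series on $\rU(d,d)$ of weight $\kappa$ and character $\chi\Psi$. We form it with a section that is spherical outside $\Sigma$, in particular at $p$. Normalise it by
\[
\prod_{i=0}^{d-1}\Gamma(\kappa-i)(2\pi i)^{i-\kappa}L^\Sigma(\kappa-i,\chi_\Q\epsilon_K^i),
\]
where $\chi_\Q$ is the Dirichlet character underlying $\chi\Psi$. Let $\cK_\chi$ be the factor with $i=2$, which is a value of the $L$-function of $(\delta_\chi\Psi^2)^*(1)$. The equivariant Tamagawa number conjecture for Tate motives over abelian fields \cite{BG,BFl}, that is, the equivariant form of the Mazur--Wiles theorem, gives
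\begin{equation}\label{MW}
\cK_\chi\doteq D(\delta_\chi)\quad\text{in }A_n.
\end{equation}

Suppose that the section at $\Sigma$ is supported on the big cell and given there by an integral Schwartz function $\Phi$. Then only positive definite $\beta$ occur in the Fourier expansion. Up to a unit, the coefficient is
\begin{equation}\label{coef}
\det(\beta)^{\kappa-d}\,\widehat\Phi(\beta)\prod_{w\notin\Sigma}F_w(\beta,\chi_\Q(w)w^{-\kappa}),
\end{equation}
where $F_w$ is the Siegel polynomial \cite[\S\S18--19]{Sh}. The same formula holds at a cusp of each component, after translation by the Siegel Levi. The functional equation of $F_p$ shows that \eqref{coef} lies in $A_n$. So $E_d(\chi)$ is integral.

For $d=3$ write $\beta=\left(\begin{smallmatrix}\beta'&x\\x^*&m\end{smallmatrix}\right)$. Let $\varphi$ be an integral Schwartz function on $(K\otimes\Q_S)^2$, extended by the standard function elsewhere. We take
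\begin{equation}\label{section}
\widehat\Phi(\beta)=\widehat\Phi'(\beta')\,\varphi(x)\,\mathbf 1_{\Z_\Sigma}(m),
\end{equation}
where $\widehat\Phi'$ is the characteristic function of a sufficiently large lattice. For $m=1$, the Siegel polynomials satisfy $F_w(\beta,Y)=F_w(\beta'-xx^*,\epsilon_K(w)wY)$. Hence the terms with $m=1$, restricted to $\rU(2,2)\times\rU(1,1)$, add up to a unit multiple of
\begin{equation}\label{FJ}
E_2(\chi\lambda^{-1})\cdot\Theta_\varphi,\qquad \Theta_\varphi=\sum_{x\in K^2}\varphi(x)\,\mathbf q^{xx^*};
\end{equation}
compare \cite{Ik}. Here $\Theta_\varphi$ is the theta series of weight one and character $\lambda$.

\subsection{Pullbacks}
Embed $\sH\times\sH$ in $\rU(2,2)$ and $\rU(3,1)\times\sH$ in $\rU(3,3)$ as in the doubling method. We let the scalar weight and the determinant character be carried by the first factor. The points of $\sH\times\sH$ are ordinary CM points, at which we evaluate forms by means of the Igusa trivialisation. Let $\Theta$ be the $\cO$-span of the functions $h\mapsto\Theta_\varphi(1,h)$ on the profinite set
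\[
\mathcal X=\sH(\Z[1/S])\backslash\sH(\Q_S).
\]
The Weil representation preserves integral Schwartz functions. So replacing $1$ by any $g\in\sH(\Q_S)$ gives the same span.

Let $\partial$ be the $p$-adic differential operator that multiplies the $\beta$-th coefficient by $\sigma$ applied to the first two columns of $\beta$. For $\phi\in\cA$, put
\[
\bL_\chi\phi(g)=\chi(\det g)^{-1}\sum_h\partial E_2(\chi)(g,h)\phi(h),\qquad
\cE_\chi(\phi)=\sum_h\partial E_3(\chi)(\cdot,h)\phi(h).
\]
The sums run over the class set of a small neat level that is pro-$w$ at every $w\in\Sigma$. The sections are given by $\Phi'$ and by \eqref{section}.

In the bounded realisation, the complex counterpart of $\partial$ differentiates in the directions normal to the ball of $\rU(3,1)$, and it preserves holomorphy there. The two operators agree at ordinary CM points \cite{EFMV}. Thus $\cE_\chi(\phi)$ is a holomorphic form of level prime to $p$ and weight $\sigma\otimes\det^\kappa$, with coefficients in $A_n$.

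For an eigenform $\phi$, the pullback formulas (\cite[\S22]{Sh}, \cite{EL}; see also \cite[\S5]{CLW22}) give:
\begin{itemize}
\item[(P1)] $\bL_\chi\phi\doteq\cL(U(\phi,\chi))\,\phi$, with a unit independent of $\phi$;
\item[(P2)] $\cE_\chi(\phi)$ is a Klingen Eisenstein series. After a fixed character twist and a twist by $\Psi$, its Galois representation is $1\oplus\delta_\chi\Psi^2\oplus U(\phi,\chi)\Psi$.
\end{itemize}
To see the constant in (P1), note that the integrals at $\Sigma$ are volumes prime to $p$. At infinity, the operator $\sigma(\partial/\partial Z)$ sends $\det(1-uZ)^{-\kappa}$ to $(\kappa)_{m_1}(\kappa-1)_{m_2}\sigma({}^tu)$ at $Z=0$. With the normalising factor this gives $\Gamma(\kappa+m_1)\Gamma(\kappa+m_2-1)$, as in \eqref{Ldef}.

Let $\fa\subset A_n$ be an ideal of finite colength.

\begin{lem}\label{cusp}
If $\cK_\chi\bL_\chi\phi\equiv0\pmod\fa$, then $\cE_\chi(\phi)$ is cuspidal modulo $\fa$.
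\end{lem}

\begin{proof}
The toroidal boundary is a disjoint union of abelian schemes. Its prime-to-$p$ torsion points are schematically dense modulo $\fa$. They are cusps of prime-to-$p$ Hecke translates of the modular curve defined by $\sH\times\rU(1,1)$. By the Iwasawa decomposition, it suffices to consider translates by the Levi subgroup and by $g\in\rU(3,1)(\Q_\Sigma)$.

The constant term of the translate of $E_3(\chi)$ along $\rU(1,1)$ is $\cK_\chi E_2(\chi)$, formed with the restricted section. The section \eqref{section} is supported on Lagrangians that meet $-\mathsf W$ trivially, because $\Phi'$ has small support. This property survives translation by $g$ and restriction. So the restricted section is an integral, compactly supported function on the open orbit $\sH(\Q_\Sigma)$. The constant terms of $\cE_\chi(\phi)$ are therefore integral combinations of values of $\cK_\chi\bL_\chi\phi$.
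\end{proof}

\begin{lem}\label{FJlem}
Let $\vartheta\in\Theta$ and $a\in A_n$. There is a finite set of functions $\varphi$, depending only on $\vartheta$ and the level of $\phi$, with the following property. If $a\,\cE_\chi(\phi)\equiv0\pmod\fa$ for each of them, then
$a\,\bL_{\chi\lambda^{-1}}(\phi\vartheta)\equiv0\pmod\fa$.
\end{lem}

\begin{proof}
The differential operators that multiply coefficients by the entries of $x$ are tangent to $\rU(3,1)$. In Serre--Tate coordinates, any integral continuous function of them acts integrally and commutes with the pullback. So the hypothesis remains true if we keep only the terms with $x\equiv0\pmod{v^e}$.

Restrict to the modular curve, take the coefficient with $m=1$, and project to the component $\sigma(\beta')$. On the remaining terms, $\beta'\equiv\beta'-xx^*\pmod{v^e}$. For large $e$, \eqref{FJ} thus gives
\[
a\sum_h\partial E_2(\chi\lambda^{-1})(g,h)\,\Theta_\varphi^{(e)}(g,h)\,\phi(h)\equiv0\pmod\fa
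\]
for all $g$. Here $\Theta^{(e)}_\varphi$ is the part of $\Theta_\varphi$ with $x\equiv0\pmod{v^e}$.

Take $e$ so divisible that $v^e=(\pi)$, with $\pi$ close to $1$ at $S$ and $\bar v$. Substituting $x=\pi x'$ shows that $\Theta_\varphi^{(e)}$ is the pullback of $\Theta_\varphi$ by the $e$-th power of the canonical Frobenius lift. At our CM points this isogeny is given by $\pi$ and $\bar\pi$ on the two factors. It therefore fixes the points, and it fixes their Igusa trivialisations modulo $\fa$. So we may replace $\Theta_\varphi^{(e)}$ by $\Theta_\varphi$.

The form $\bL_{\chi\lambda^{-1}}(\phi\vartheta)$ is determined by its values at finitely many $g\in\sH(\Q_S)$. For each of them choose $\varphi$ with $\Theta_\varphi(g,\cdot)=\vartheta$.
\end{proof}

\subsection{Bounding the congruences}
We use the Hecke operators at the split primes outside $\Sigma$, including $p$. At $p$ we take the coefficients of the characteristic polynomial of crystalline Frobenius at $v$, normalised as in (P2). They act integrally \cite{FP}.

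Let $\phi$ be an eigenform, and put $\mathbf U=U(\phi,\chi)\Psi$ and $\boldsymbol\delta=\delta_\chi\Psi^2$. For $g_0\in G_v$, set
\[
\mathsf d(g_0)=(1-\boldsymbol\delta(g_0))\det(1-g_0\mid\mathbf U)\det(\boldsymbol\delta(g_0)-g_0\mid\mathbf U).
\]

\begin{prop}\label{ribet}
Fix a neat level, hyperspecial outside $\Sigma$, and let $\kappa$ be large in terms of this level and $\sigma$. Let $F$ be a cusp form over $A_n/\fa$ with the weight and Hecke eigenvalues of $\cE_\chi(\phi)$. Then
\[
\mathsf d(g_0)^C\,D(U(\phi,\chi))\,D(\delta_\chi)\,F=0,
\]
where $C$ depends only on $\#\Sigma$, $\bar U(\phi,\chi)$ and $\bar\delta_\chi$.
\end{prop}

\begin{proof}
\emph{Step 1: Galois representations.}
For large $\kappa$, cusp forms commute with base change. This follows from the vanishing of higher direct images on the minimal compactification \cite[Thm.~3.9]{Lan} and Serre vanishing. Let $\bT$ be the local factor, determined by $F$, of the cuspidal Hecke algebra over $A_n$. It is reduced, and it has a quotient $\bT/J=B:=A_n/\mathrm{Ann}(F)$.

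At each characteristic zero point of $\bT$ there is a semisimple four-dimensional representation $\rho$ of $G_K$, crystalline at $p$ and compatible with the Hecke operators (\cite[Appendix]{Gol}, \cite{BLGGT}). Its characteristic polynomials have coefficients in $\bT$, and modulo $J$ they are those of $1\oplus\boldsymbol\delta\oplus\mathbf U$. Put $g^*=\boldsymbol\delta(g)(cgc)^{-1}$. By \cite{BC}, $\rho$ has a nondegenerate \emph{symmetric} form with $\langle gx,y\rangle=\langle x,g^*y\rangle$.

The crystalline Frobenius at $v$ has a unique unit eigenvalue, which lies in $\bT$ by Hensel's lemma. So $G_v$ stabilises a line, spanned by a vector $w$, and acts on it by a character $\nu:G_v\to1+J$. Let $P\in\bT[Y]$ be the characteristic polynomial of $g_0$ on the quotient by this line. Put
\[
t=P(g_0),\qquad d=P(\nu(g_0)),\qquad u=d-t.
\]
Then $t$ maps $\rho$ into the line, $tw=dw$, and $u^2=du$. Modulo $J$, the element $d$ divides $\mathsf d(g_0)$.

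Suppose that at some point the line is stable under $G_K$, with character $\eta$. The weights of $\rho$ at $\bar v$ are $m_1+2$, $m_2+1$, $0$ and $3-\kappa$. By unitarity of the local components, the motivic weight of $\eta$ differs from $\kappa-3$ by at most $3$. So $\eta$ has weight $3-\kappa$ at $\bar v$. The constituent $g\mapsto\eta(g^*)$ then has weight $0$ at $v$, and hence equals $\eta$. It follows that $d'=\tr(t(g_0^*-g_0))$ vanishes at every such point. Modulo $J$ we have $d'\equiv d\,(\boldsymbol\delta(g_0)-1)$.

\emph{Step 2: relations.}
Choose a splitting field of the residual representations that is Galois over $\Q$. All our representations factor through the Galois group $G$ over $K$ of its maximal pro-$p$ extension unramified outside $\Sigma\cup\{p\}$. The number of generators of $G$ is bounded in terms of the stated data. By Shirshov's height theorem, there is a bounded number of generators $g_1,\dots,g_e$ that also span the image $\mathcal R$ of $\bT[\![G]\!]$ as a $\bT$-module.

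Call $(X_i)\in\bT[\![G]\!]^e$ a \emph{relation} if
\[
\sum_iX_i(g_i-1)w\in\bT w+J\mathcal Rw.
\]
Relations form a left module. We claim that any $e$ relations, forming a matrix $X=(X_{ji})$, satisfy
\begin{equation}\label{det}
\mathsf d(g_0)^{C}\det(X\mid\mathbf U)\det(X\mid\boldsymbol\delta)=0\quad\text{in }B,
\end{equation}
with $C$ bounded in terms of $e$.

Put $b_i=ug_iw$. Then $d(g_i-1)w=b_i+(\tr(tg_i)-d)w$, and $\tr(tg_i)-d\in J$. Applying $du$ to the $j$-th relation gives $\sum_iuX_{ji}b_i=\sum_i\epsilon_{ji}b_i$ for some $\epsilon_{ji}\in J$. Hence the vector $(b_i)$ is killed by the block matrix
\[
M=\bigl(uX_{ji}u-\epsilon_{ji}u\bigr)_{j,i}+t\cdot\mathrm{Id}.
\]
At a point where $dd'\ne0$ the line is not stable, so $(b_i)\neq0$. Thus $dd'\det M=0$ at every point.

The determinant of $M$ is an integral polynomial in the characteristic coefficients of words in its blocks \cite{Ch}. So it lies in $\bT$, and modulo $J$ it can be computed on $1\oplus\boldsymbol\delta\oplus\mathbf U$. There $u$ acts by $0,d,d$, and we find $\det M\equiv d^{7e}\det(X\mid\mathbf U)\det(X\mid\boldsymbol\delta)$. This proves \eqref{det}.

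\emph{Step 3: relations for $\mathbf U$.}
Let $I$ be the kernel of the augmentation $\Z_p[\![G/G_v]\!]\to\Z_p$. Let $\mathcal M$ be the kernel of the surjection $\Z_p[\![G]\!]^e\to I$ given by the $g_i-1$. Elements of $\mathcal M$ are relations. Their common zeros in $V^e$, for a $G$-module $V$, are the cocycles that vanish on $G_v$. These form the group $H^1(G,G_v;V)$.

For simple $V$, relative $H^1$ is unchanged by inflation to $G_{K,\Sigma\cup p}$ and relative $H^2$ injects. The relative Euler characteristic there is zero. So
\[
\dim\mathrm{Hom}_G(\mathcal M,V)=e\dim V-h^1(G,G_v;V)+h^2(G,G_v;V)\le e\dim V.
\]
By Nakayama's lemma $\mathcal M$ has $e$ generators. Their matrix $X'$ satisfies $\det(X'\mid\mathbf U)\doteq D(U(\phi,\chi))$ in $B$.

\emph{Step 4: relations for $\boldsymbol\delta$.}
By symmetry of the form, $\langle(g-g^*)w,w\rangle=0$. Hence $t^*(g-g^*)w=0$ for all $g\in G$. Subtracting the augmentation from $t^*(g-g^*)$ gives a further relation.

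Let $Y$ be the quotient of $B^e$ by all relations, evaluated on $\boldsymbol\delta$. Its Matlis dual consists of cocycles $z$ with values in $B^\vee(\boldsymbol\delta)$ that vanish on $G_v$. Extend $z$ linearly to the group algebra. Since $t^*$ acts on $\boldsymbol\delta$ by $d$, the new relations say that
\[
d\,\bigl(z(g)+z(cgc)\bigr)=(\boldsymbol\delta(g)-1)\,z(t^*).
\]
This is exactly the condition for $dz$ to extend to a cocycle of $G_\Q$ for the odd character $\boldsymbol\delta$, with value $-z(t^*)$ at $c$. We obtain a linear map from $Y^\vee$ to $H^1(G_{\Q,\Sigma\cup p},G_p;B^\vee(\boldsymbol\delta))$ whose kernel is killed by $d$. Therefore $d^eD(\delta_\chi)\in\mathrm{Fitt}_B(Y)$. This Fitting ideal is generated by the $\det(X''\mid\boldsymbol\delta)$, as $X''$ runs over square matrices of relations.

Finally, let $P_{\mathbf U}$ be the characteristic polynomial of $g_0$ on $\mathbf U$. Apply \eqref{det} to
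\[
X=(g_0-\boldsymbol\delta(g_0))X'+P_{\mathbf U}(g_0)X''.
\]
The first term vanishes on $\boldsymbol\delta$ and the second on $\mathbf U$. The two multipliers contribute factors of $\mathsf d(g_0)$. Varying $X''$ gives the proposition.
\end{proof}

\section{Nonvanishing}\label{sec:nonv}

Assume that $p\nmid N$, and choose $K$ so that every prime dividing $2Np$ splits. Choose a prime $q$ that is inert in $K$ and splits completely in $\Q(\bar T,\mu_{8Np})$.

\subsection{Level raising}
\begin{lem}\label{raise}
There is a newform $f'$ of weight $2\le k'\le p+1$ and level dividing $8Nq$, special and of Iwahori level at $q$, with $\bar T_{f'}(j)\cong\bar T$ for some $j$.
\end{lem}

\begin{proof}
The representation $\bar T$ occurs in weight two and level $8Np^a$ for some $a$. By Ihara's lemma \cite[Thm.~4.1]{Ri}, the degeneracy map on cohomology at $q$ is injective modulo $\varpi$ after localisation at $\bar T$. Its composite with its adjoint has determinant $T_q^2-\langle q\rangle(q+1)^2$ up to a unit, which lies in the maximal ideal. So there is a form new at $q$ in this localisation. Transfer it to the quaternion algebra ramified at $q$ and $\infty$. At neat level, the functor from coefficient modules to automorphic forms is exact. Hence the eigensystem occurs with an irreducible representation of $\mathrm{GL}_2(\mathbf F_p)$ as coefficients, and lifts to characteristic zero.
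\end{proof}

Choose an algebraic character $\xi$ of $\Gamma_K$ such that $U=T_{f'}(j)\xi$ is in the range of \eqref{Ldef}. Extend the quaternionic form to $\mathrm{GU}(\mathsf W)$ by a central character. Then
\[
U=U(\phi,\chi),\qquad m_1-m_2=k'-2,
\]
for an eigenform $\phi\in\cA$ with $\bar\phi\ne0$. The representation $\bar\sigma$ is irreducible under $\mathrm{SL}_2(\mathbf F_p)$, and $\delta_\chi$ is unramified at $qd_K$.

\subsection{A CM form}
Let $l\nmid 2Np$ be a sufficiently large split prime, and add it to $S$. Let $\Gamma_l$ be the Galois group of the anticyclotomic $\Z_l$-extension of $K$.

\begin{lem}\label{CM}
There exist an eigenform $h\in\cA$, a form $\phi_1$ in the span of the translates of $\phi$, and $\vartheta_1\in\Theta$, such that:
\begin{itemize}
\item[(i)] $\phi_1\vartheta_1$ has a nonzero component in the eigenspace of $h$;
\item[(ii)] $U(h,\chi\lambda^{-1})=\eta_1\oplus\eta_2$, and the normalised $L$-values of $\eta_1,\eta_2$, with Euler factors removed only at the split primes of $S$, are units;
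\item[(iii)] $\bar\eta_i(\tau)\ne1$ for every $\tau\in G_K$ that generates $\Gamma_l$.
\end{itemize}
\end{lem}

\begin{proof}
We use two known theorems about twists by the finite order characters $\epsilon$ of $\Gamma_l$.

The first concerns a critical Hecke character that is not residually self-dual, and whose local components at the nonsplit primes of its conductor are nontrivial modulo $\varpi$. Then infinitely many of its twists have unit normalised $L$-value (\cite[Thm.~B]{Hs12}, in the form of \cite[Thm.~1.5]{He}).

The second concerns a self-dual Rankin--Selberg product of $f'$ with a CM form of larger weight, all of whose local signs are $+1$. For large $l$, its anticyclotomic $l$-adic $L$-function is nonzero \cite[Thms.~A, B]{Hs14}. So all but finitely many twisted central values are nonzero.

Twist the representation generated by $\phi$ by a character of the determinant, so that its archimedean component becomes $\mathrm{Sym}^{k'-2}$. Call the result $\pi$. Choose a splitting character $\chi_0$ of weight two, unramified outside $S\smallsetminus\{l\}$, such that the resulting twist of the Steinberg representation at $q$ is ramified. Then $L(\frac12,\pi\times\chi_0\epsilon)$ is a value of the second kind, with a CM form of weight $k'+1$. When it is nonzero, the Rallis inner product formula \cite{Har,Ya} gives a nonzero theta lift $\pi'$ of $\pi$ to the unitary group of a positive plane $\langle1\rangle\oplus\langle m\rangle$.

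By the seesaw identity, the period of the lift of $\phi_1$ against a character $(\chi_1,\chi_2)$ of the torus $\mathcal T=\rU(1)\times\rU(1)$ is
\begin{equation}\label{seesaw}
\int\phi_1\,\theta(\chi_1)\,\theta(\chi_2).
\end{equation}
At infinity use the extremal weight vector that is Gaussian on the first line. Give that line the splitting character $\lambda$. Then $\theta(\chi_1)\in\Theta[1/p]$. The lift $\theta(\chi_2)$ is a CM form. If \eqref{seesaw} is nonzero, the contragredient of $\theta(\chi_2)$, with the determinant twist undone, gives $h$ satisfying (i).

One of the two characters of $\theta(\chi_2)$ is its splitting character, and the other also involves $\chi_2$. So $\eta_1$ is a fixed character times $\epsilon^{\pm1}$. Replacing $(\chi_1,\chi_2)$ by $(\chi_1\epsilon'^{-1},\chi_2\epsilon')$ leaves $\eta_1$ fixed and multiplies $\eta_2$ by $\epsilon'^{\pm1}$.

Both characters satisfy $\eta_i\circ\mathrm{Ver}=\delta_\chi\varepsilon$. This is unramified at $d_K$, so $\eta_i$ is not residually self-dual. At a prime $w\mid qd_K$, the $p$-part of the units of $K_w$ lies in $\Z_w^\times$, because $q\equiv1\pmod p$. Thus $\eta_i$ has order prime to $p$ on these units, and the first theorem applies to both characters. In particular we may fix $\epsilon$ of large order such that $\pi'\ne0$ and the $L$-value of $\eta_1$ is a unit.

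Choose a character $\nu=(\chi_1,\chi_2)$ with nonzero period. We claim that the period is nonzero for all but finitely many twists $\epsilon'$. This is Vatsal's argument \cite{Va}, in the form of \cite[\S5]{CH}, and we recall it. View $\pi'$ on the associated definite quaternion algebra, where it is a twist of $f'$. Take the $p$-adic avatar $\phi'$ of a vector that is spherical up to twist at $l$, and that transforms by $\nu$ under the maximal compact subgroup of $\mathcal T$ away from $l$. The periods are then sums over a group $\mathcal G=\mathcal G_0\times\Z_l$ with $\mathcal G_0$ finite. Distinct elements of $\mathcal G_0$ do not differ by an id\`ele trivial at $l$.

Put $g_a=\left(\begin{smallmatrix}l^a&1\\0&1\end{smallmatrix}\right)$. Suppose that the period vanishes for some $\epsilon'$ of conductor $l^a$. Taking the trace to the field of values of $\phi'$ and $\nu$ gives
\[
\sum_{t_0\in\mathcal G_0}\nu(t_0)^{-1}\phi''(tt_0g_a)=0\quad\text{for all }t.
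\]
Here $\phi''$ belongs to a fixed finite set of nonzero combinations of unipotent translates of $\phi'$ at $l$. Each of them is an eigenvector for a nontrivial character of a unipotent subgroup. By \cite[Thm.~2.9, Cor.~2.10]{CV}, the tuples $(tt_0g_a)_{t_0}$ become dense in the product of the corresponding fibres of the reduced norm as $a\to\infty$.

If the identity held for infinitely many $a$, some $\phi''$ would be constant on these fibres, and hence zero on them. It would then vanish above a coset of the norms from $K$. This forces $f'$ to have CM by $K$, which is impossible because $f'$ is special at $q$. The claim follows.

We can now choose $\epsilon'$ of large order such that \eqref{seesaw} is nonzero and the $L$-value of $\eta_2$ is a unit. Since $\epsilon$ and $\epsilon'$ have large order, (iii) holds and both $\eta_i$ are ramified at $l$. The Euler factors at the other split primes of $S$ are units, since their Frobenius elements have infinite order in $\Gamma_l$.
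\end{proof}

Let $L_0$ contain $K$ and the splitting fields of the $\bar\eta_i$. Let $\tau\in G_{\Q^{\rm ab}}$ be a pro-$l$ element that generates $\Gamma_l$. In a tower of type $\tau$, the Euler factors of the $\eta_i$ at $Q$ are units by (iii). So (ii) and Katz's congruences give
\begin{equation}\label{unit}
\cL(U(h,\chi'))\doteq E(\chi')\qquad\text{whenever }\bar\chi'=\bar\chi\bar\lambda^{-1},
\end{equation}
where $E(\chi')$ is the product of the Euler factors above $qd_K$. The reduction of $E(\chi')$ divides a power of
\[
e_{K,q}=\prod_{w\mid qd_K}(\Psi(w)-1)\in\bar A,
\]
which is nonzero by (T2).

\subsection{Products of theta constants}
\begin{lem}\label{span}
Let $\phi'\in\bar\cA$. For every sufficiently large $M$, the form $\phi'$ is a sum of products $\phi_0\vartheta_1\cdots\vartheta_M$, where $\phi_0$ is a translate of $\bar\phi$ and $\vartheta_i\in\bar\Theta$.
\end{lem}

\begin{proof}
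The $\Theta_\varphi$ are restrictions of the Siegel theta constants of genus four whose level is supported on $S$. For $8\mid n$, the theta constants of level $(n,2n)$ have no common zero and define an immersion of the moduli space into projective space, in every characteristic prime to $n$ \cite[\S6]{Mu}.

The vector $(\Theta_\varphi(1,h))_\varphi$ is the theta null point of a fixed ordinary CM abelian fourfold, with its $S$-adic level structure moved by $h$. So it is nonzero modulo $\varpi$. If $h$ and $h'$ give proportional vectors, then $(1,h'h^{-1})$ is induced by an $S$-quasi-isogeny of the reduction. This lifts to the canonical lift, so $h=h'$ in $\mathcal X$. Thus $\bar\Theta$ separates the points of $\mathcal X$ projectively.

Fix a finite family in $\bar\Theta$ with no common zero, and a finite open partition of $\mathcal X$ on whose parts it is constant. By compactness, the family can be enlarged so that the fibres of its map to projective space refine the partition. Points with proportional coordinates then have equal coordinates. By interpolation on a finite subset of projective space, homogeneous polynomials of any large degree give all functions constant on the parts.

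Finally, the translates of $\bar\phi$ span $\bar\sigma$ at each point, by strong approximation and the irreducibility of $\bar\sigma$. So $\phi'$ is a combination of these translates with locally constant coefficients. Apply the previous paragraph to the coefficients.
\end{proof}

\subsection{The divisibility over $K$}
\begin{thm}\label{divis}
There is a finite collection of residual representations with the following property. In any tower of type $\tau$ that satisfies the conclusion of Corollary~\ref{generic} for this collection, $\bar\cL(U)$ divides $\bar D(U)\,e_{K,q}^{\,a}$ for some $a$.
\end{thm}

\begin{proof}
Scale $h$ so that $\bar h\ne0$. Apply Lemma~\ref{span} to $\bar h$, with $M$ such that $\bar\lambda^{M}=\bar\lambda$. Choose a neat level fixing all the forms that occur, as well as $\phi_1$ and $\vartheta_1$. Let $\cA_0$ and $\Theta_0$ be the submodules of that level. The collection consists of the reductions of $U(\phi',\chi\lambda^{-j})$ and $\delta_{\chi\lambda^{-j}}$, for eigenforms $\phi'\in\cA_0$ and $0\le j\le M$.

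At level $n$ of the tower, replace $\chi$ by $\chi\xi_n$. Here $\xi_n$ is an algebraic character of $\Gamma_K$ that tends to $1$ $p$-adically, with weight large enough for Proposition~\ref{ribet} to apply to the finitely many levels used below. Write $\bL_j$ for the limit of the operators $\bL_{\chi\xi_n\lambda^{-j}}$ on $\cA_0\otimes A$. Write $\cL$, $\cK$ and $E$ for the limits of $\cL(U\xi_n)$, $\cK_{\chi\xi_n}$ and $E(\chi\xi_n\lambda^{-1})$. By Lemma~\ref{hida}, $\bar\cL\doteq\bar\cL(U)$. By \eqref{MW}, $\cK\doteq D(\delta_\chi)\ne0$.

\emph{Primes other than $(\varpi)$.}
The Hodge--Tate weights of $1\oplus\delta_\chi\oplus U$ at $v$ are distinct. By Sen's theorem, there is $g_0$ in the inertia group for which the limit of $\mathsf d(g_0)$ is a nonzero constant. Apply Lemma~\ref{cusp}, Proposition~\ref{ribet} and Lemma~\ref{FJlem} to $\phi_1$, with $\fa=(\cK_{\chi\xi_n}\cL(U\xi_n),\varpi^n)$. In the limit,
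\[
\varpi^b\,D(U)\,\cK\,\bL_1(\phi_1\vartheta_1)\in\cK\cL\,(\cA_0\otimes A)
\]
for some $b$. Cancel $\cK$ and project to the eigenspace of $h$. By Lemma~\ref{CM}(i), (P1) and \eqref{unit}, we find that $\cL$ divides $\varpi^{b'}D(U)E$ for some $b'$.

\emph{The prime $(\varpi)$.}
It remains to prove that $\bar\cL\neq0$. Put
\[
\mathcal N_j=\{\phi'\in\bar\cA_0:\ \bar\bL_j\phi'=0\text{ in }\bar\cA_0\otimes\bar A\}.
\]
We claim that
\begin{equation}\label{chain}
\mathcal N_j\cdot\bar\Theta_0\subset\mathcal N_{j+1}\qquad(0\le j<M).
\end{equation}
Choose $g_0\in G_v$ acting trivially on all the residual representations of the collection, with $\Psi(g_0)\ne1$. This is possible by (T2), and then $\bar{\mathsf d}(g_0)\neq0$.

Let $\fa$ be an open ideal of $A$ containing $\varpi$. For almost all $n$, Lemma~\ref{cusp} shows that $\cE_{\chi\xi_n\lambda^{-j}}$ maps $\mathcal N_j$ to cusp forms modulo $\fa$. This map is Hecke equivariant, by (P2). The space $\mathcal N_j$ has a Hecke-stable flag, and the eigensystems on its graded pieces lift to characteristic zero. Apply Proposition~\ref{ribet} successively along the flag. The whole image is then killed by a product of factors $\mathsf d(g_0)^CD(U')D(\delta')$. The limit $a_j\in\bar A$ of this product is nonzero and independent of $\fa$.

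By Lemma~\ref{FJlem}, $a_j\bar\bL_{j+1}(\phi'\vartheta)\equiv0\pmod\fa$ for $\phi'\in\mathcal N_j$ and $\vartheta\in\bar\Theta_0$. Since $\fa$ is arbitrary and $\bar A$ is a domain, \eqref{chain} follows.

Suppose that $\bar\cL=0$. Then $\mathcal N_0$ contains all translates of $\bar\phi$ of our level. By \eqref{chain} and the choice of $M$, we get $\bar h\in\mathcal N_M$. But (P1) and \eqref{unit} show that $\bar\bL_M\bar h$ is a nonzero multiple of $\bar h$. This contradiction proves that $\bar\cL\ne0$. Hence $\cL$ divides $D(U)E$, and we conclude by reducing modulo $\varpi$.
\end{proof}

\section{Proof of the main results}

\subsection{Good primes with distinct roots}\label{sec:good}
Suppose that $p\nmid N$ and that the Hecke polynomial at $p$ has distinct roots. Fix a general $s$, and put $T=T_f(s)$.

Carry out the choices of Section~\ref{sec:nonv} for two pairs $(K,q)$ and $(K',q')$, with $qd_K$ prime to $q'd_{K'}$ and with the same prime $l$. The group $G_{\Q^{\rm ab}}$ surjects onto the product of the two anticyclotomic $\Z_l$-groups, so one element $\tau$ serves both pairs. Take a tower of type $\tau$ that satisfies (T2) for the union of the two sets $S$. Enlarge it by Corollary~\ref{generic} for both collections in Theorem~\ref{divis}.

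We have $\bar U\cong\bar T|_{G_K}$. So $\bar D(U)\doteq\bar D(T)\ne0$, and $\bar\cL(U)\doteq\bar\cL_{\rm Gr}(T)$ by Lemma~\ref{hida}. Proposition~\ref{BF} and Theorem~\ref{divis} give
\[
\bar\fd(T)\,\bar\fd(T\otimes\epsilon_K)\,\bar D(T)\ \big|\ \bar\cL_{\rm Gr}(T)\ \big|\ \bar D(T)\,e_{K,q}^{\,a}.
\]
Both factors $\fd$ are integral by Proposition~\ref{defect}. Hence $\bar\fd(T)$ divides a power of $e_{K,q}$. In the same way it divides a power of $e_{K',q'}$. These two elements are coprime by (T2), so $\fd(T)$ is a unit. Thus $\fd_f(s)$ is a unit for every general $s$, and Conjecture~\ref{conj} holds for $f$.

\subsection{Proof of Theorem~\ref{thmA}}\label{sec:bad}
Now let $f$ be arbitrary. Let $\widetilde H$ be the completed homology of modular curves of a neat tame level supported on $S$, localised at the residual representation of $f$. Let $\bT$ now denote its Hecke algebra. By irreducibility, $\widetilde H=\rho_\bT\otimes_\bT\Pi$, where $\rho_\bT$ has rank two. The module $\Pi$ is finitely generated and projective over $\cO[\![\mathrm{GL}_2(\Z_p)]\!]$.

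Nakamura \cite[\S3]{Na} constructs continuous maps from $\widetilde H$ to the Iwasawa cohomology of $\widetilde H(1)$ over $\Q(\mu_m)$, for all $m$ prime to $S\cup\{p\}$. They commute with $\bT$ and $\mathrm{GL}_2(\Q_p)$. On each classical eigenquotient they induce Kato's $S$-imprimitive zeta morphism. This construction needs only residual irreducibility. The local hypotheses in \cite{Na} serve afterwards to remove the factor $\Pi$, which we keep.

Fix a general $s$. The limit complex of $\rho_\bT(s)\Psi$ has the form $[\bT[\![x]\!]^{e+1}\to\bT[\![x]\!]^e]$. By the first step in the proof of Corollary~\ref{generic}, applied to the Tate dual, we can choose the tower so that some maximal minor $\mu$ is nonzero modulo the maximal ideal of $\bT$.

Apply Nakamura's maps to $\gamma\otimes\Pi$, where $\gamma$ is the sum of bases of the two eigenspaces of $c$ on $\rho_\bT$. Take the limit, and then the coordinate corresponding to $\mu$. We obtain a power series $Z$ whose coefficients are $\bT[\mathrm{GL}_2(\Q_p)]$-endomorphisms of $\Pi$. Consider the eigenquotient of a newform $g$, and let $T'$ be the corresponding specialisation of $\rho_\bT(s)$. By Proposition~\ref{defect}, $Z$ acts on it by a unit multiple of the scalar $\fd(T')\mu(g)$.

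Classical vectors are dense, so the coefficients of $Z$ commute. Together with $\bT$ they generate a complete semilocal algebra. Let $\Pi'$ be the local summand of $\Pi$ for this algebra that contains $f$. Since $\mu$ is nonzero modulo the maximal ideal, $\bar\fd(T')$ is the same, up to a unit, for all $g$ occurring in $\Pi'$.

The summand $\Pi'$ is nonzero and projective. Every irreducible representation of $\mathrm{GL}_2(\mathbf F_p)$ in characteristic $p$ lifts to an algebraic representation. So some $g$ of level prime to $p$ occurs in $\Pi'$. If its roots at $p$ coincide, they have noncritical slope. The eigenvariety sheaf of $\Pi'$ is a direct summand of that of $\Pi$, hence locally projective over weight space \cite{Em}. Therefore classical forms of the same slope and arbitrarily large weight occur in $\Pi'$. These are old at $p$ and have distinct roots.

For such a form $\fd(T')$ is a unit, by \S\ref{sec:good} and Proposition~\ref{defect}. The same then holds for $f$. As $s$ was any general character, Theorem~\ref{thmA} follows. \qed

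\subsection{Proof of Corollary~\ref{corB}}
Under the hypotheses, $\bar T_f|_{G_{\Q_p}}$ is irreducible \cite[Thm.~2.6]{Edi}. Theorem~\ref{thmA} therefore applies to $f$ and all its twists. The equivalence with the signed main conjectures is \cite[Prop.~2.22]{CLW26}. \qed

\end{document}
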